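\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
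\newcommand{\calP}{\mathcal{P}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\dch}{\mathrm{dch}}
\newcommand{\Imot}{I^{\mathfrak{m}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{On mixed Tate motives over some non-abelian number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the generation theorems of Deligne and Brown for a quintic field $K$ with Galois group $S_5$: the category of mixed Tate motives over $\calO_K[1/2]$ is generated by the motivic fundamental groupoid of one projective line with five punctures and good reduction.
Its real periods of all weights are therefore spanned by iterated integrals in a fixed alphabet of four letters.
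The same holds, with three letters, for the cubic fields of discriminants $-23$ and $-44$.
The proof evaluates motivic iterated integrals on the Galois conjugates of a path and reduces the result modulo $2$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $K$ be a number field, and let $R$ be its ring of $S$-integers for a finite set $S$ of primes.
We write $\MT(R)$ for the Tannakian category of mixed Tate motives over $R$ with rational coefficients \cite{DeligneGoncharov2005}.
Its Galois group is determined by Borel's computation of the ranks of the $K$-groups of $R$ \cite{Borel1974}.
That computation does not tell us which varieties realize the objects of $\MT(R)$, or which integrals give their periods.

Objects of $\MT(R)$ of arbitrarily large weight come from the fundamental groupoids of punctured projective lines.
For this, the punctures and base points are required to be $K$-rational and to have \emph{good reduction} over $R$, which means that distinct points stay distinct, and tangent vectors stay nonzero, modulo every prime of $R$.
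In some cyclotomic cases a single such curve is known to generate the whole category.

\begin{theorem}[Deligne \cite{Deligne2010}, Hirose \cite{Hirose2024}]\label{thm:DeligneHirose}
Let $N>1$ be a power of $2$ or of $3$.
Then $\MT(\bbZ[\mu_N,1/N])$ is generated by the motivic fundamental groupoid of $\bbG_m\setminus\mu_N$.
\end{theorem}

Deligne treated $N=2,3,4,8$, as well as the ring $\bbZ[\mu_6]$, and the remaining cases are due to Hirose.

\begin{theorem}[Brown \cite{Brown2012}]\label{thm:Brown}
The category $\MT(\bbZ)$ is generated by the motivic fundamental groupoid of $\bbP^1\setminus\{0,1,\infty\}$.
\end{theorem}

For general fields, Goncharov \cite{Goncharov1995} conjectured that multiple polylogarithms account for all mixed Tate motives.
The number field case was recently established.

\begin{theorem}[Kupers--Rudenko--Sierra {\cite[Corollary~B]{KRS}}]\label{thm:KRS}
Over a number field, the classes of framed mixed Tate motives are spanned by motivic multiple polylogarithms.
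\end{theorem}

In this statement the arguments of the polylogarithms may change with the weight, and the individual terms may be ramified at primes where the given motive is not.
Theorems~\ref{thm:DeligneHirose} and~\ref{thm:Brown} are sharper in both respects.
Control of the ramification matters, for example, in the motivic Chabauty--Kim method; see \cite{DanCohenWewers2016,DanCohen2020}.
This leaves the following problem.

\begin{problem}\label{prob:main}
For which rings $R$ is $\MT(R)$ generated by the motivic fundamental groupoid of a single punctured projective line with good reduction over $R$?
In particular, can this happen when $K$ is not abelian over $\bbQ$?
\end{problem}

We know of no non-abelian example in the literature.
Broadhurst's conjectures on multiple Landen and Watson values \cite{BroadhurstLanden,BroadhurstWatson}, which suggest further examples, also concern abelian fields.
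The proofs of Theorems~\ref{thm:DeligneHirose} and~\ref{thm:Brown} start from the fact that classical polylogarithms at roots of unity give generators of the rational $K$-groups in every weight.
For a non-solvable field there is no such family to start from.

We answer the second question of Problem~\ref{prob:main} affirmatively, and we do so even for a non-solvable field.
Let $\alpha$ be the unique real root of one of the polynomials $f$ below, let $K=\bbQ(\alpha)\subset\bbR$, and let $\bz=(z_1,\dots,z_r)$ be the sequence in the same row.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
 & f & \text{Galois group} & r & \bz\\ \hline
\text{(a)} & x^3-x-1 & S_3 & 2 & (\alpha^4,\ \alpha^7)\\
\text{(b)} & x^3-x^2-x-1 & S_3 & 2 & (\alpha^2,\ 1)\\
\text{(c)} & x^5-x^4+2x^2-x+1 & S_5 & 3 & \bigl(\alpha^2,\ \frac{\alpha-1}{\alpha+1},\ 1\bigr)
\end{array}
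\end{equation}
Put
\[
C_{\bz}\coloneqq\bbP^1_K\setminus\{0,-z_1,\dots,-z_r,\infty\},
\]
and let $\Pi_{\bz}$ be the motivic torsor of paths on $C_{\bz}$ from the tangent vector $1$ at $0$ to the point $1$.

\begin{maintheorem}\label{thm:mainA}
In each of the cases in \eqref{eq:table}, the curve $C_{\bz}$ with these base points has good reduction over $\calO_K[1/2]$, and the coordinate ring of $\Pi_{\bz}$ generates the Tannakian category $\MT(\calO_K[1/2])$.
\end{maintheorem}

We obtain this from a statement about periods.
Set $z_0\coloneqq0$.
For a word $w=(i_1,\dots,i_n)$ in the alphabet $\{0,1,\dots,r\}$, consider the real number
\begin{equation}\label{eq:integral}
I(w)\coloneqq\int_{0<s_1<\cdots<s_n<1}\frac{ds_1}{s_1+z_{i_1}}\cdots\frac{ds_n}{s_n+z_{i_n}},
\end{equation}
regularized at $0$ in the usual way if $i_1=0$.
It is the period of a motivic iterated integral $\Imot(w)$.
We denote by $\calH_n$ the $\bbQ$-span of the $\Imot(w)$ with $w$ of length $n$.
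It is contained in the space $\calP_n$ of all real effective motivic periods of weight $n$ of $\MT(\calO_K[1/2])$, whose definition is recalled in Section~\ref{sec:periods}.
Define integers $d_n$, depending on $r$, by
\begin{equation}\label{eq:dn}
\sum_{n=0}^{\infty}d_nt^n=\frac{1}{1-rt-rt^2}.
\end{equation}
They are $1,2,6,16,44,120,\dots$ for $r=2$, and $1,3,12,45,171,648,\dots$ for $r=3$.

\begin{maintheorem}\label{thm:mainB}
In each of the cases in \eqref{eq:table}, we have $\calH_n=\calP_n$ and $\dim_{\bbQ}\calH_n=d_n$ for all $n\geq0$.
In particular, the period of any element of $\calP_n$ is a $\bbQ$-linear combination of the integrals \eqref{eq:integral} of length $n$.
\end{maintheorem}

Since $d_n>r^n$ for $n\geq2$, the iterated integrals along one path in a smaller alphabet cannot span $\calP_n$.

Theorem~\ref{thm:mainB} also produces the $K$-theory classes that were not available at the outset.
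Let $U$ be the prounipotent radical of the Galois group of $\MT(\calO_K[1/2])$.
Its coordinate ring $\calO(U)$ is the graded Hopf algebra of framed objects, and for $n\geq2$ the primitive part of $\calO(U)_n$ is $K_{2n-1}(K)\otimes\bbQ$.

\begin{corollary}\label{cor:Ktheory}
In each of the cases in \eqref{eq:table} and for every $n\geq2$, each element of $K_{2n-1}(K)\otimes\bbQ$ is a $\bbQ$-linear combination of the classes in $\calO(U)$ of the $\Imot(w)$ with $w$ of length $n$.
\end{corollary}

By Borel's theorem \cite{Borel1977}, the regulators of these classes compute the Dedekind zeta values $\zeta_K(n)$ up to the usual elementary factors.
Thus one alphabet serves for all $n$.

We do not settle the first question of Problem~\ref{prob:main}.
What we prove is a sufficient condition, stated in the next subsection, which can be tested by a finite computation with square classes.

\subsection{Triangular sequences of $2$-units}
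Let $K\subset\bbR$ be any number field with a real embedding, and let $R\coloneqq\calO_K[1/2]$.
For a sequence $\bz=(z_1,\dots,z_r)$ of positive elements of $K$ with $r\geq1$, and for $0\leq i\leq r$, let $\Gamma_i$ be the subgroup of $K^{\times}$ generated by the squares, by $-1$, and by $1+z_1,\dots,1+z_i$.

\begin{definition}\label{def:triangular}
We call $\bz$ \emph{triangular} if the following conditions hold.
\begin{enumerate}
\item[(T1)] The elements $z_i$, $1+z_i$, and $z_i-z_k$ with $i\neq k$ belong to $R^{\times}$.
\item[(T2)] The classes of $1+z_1,\dots,1+z_r$ in $K^{\times}/K^{\times2}$ are linearly independent over $\bbF_2$.
\item[(T3)] We have $1-z_i/z_k\in\Gamma_{i-1}$ whenever $1\leq i<k\leq r$.
\item[(T4)] For each $k$ with $1\leq k\leq r$, either $z_k$ is a square in $K$, or $z_k>z_1$ and $z_k(1+z_1)$ is a square in $K$.
\end{enumerate}
\end{definition}

Condition (T1) expresses good reduction, and (T4) forces $z_1$ to be a square.
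We use the notation $C_{\bz}$, $\Pi_{\bz}$, $\calH_n$, $\calP_n$, and $d_n$ for every triangular sequence.

\begin{maintheorem}\label{thm:mainC}
Suppose that $K$ has degree $2r-1$, exactly one real place, and exactly one prime above $2$.
Let $\bz$ be a triangular sequence of length $r$ in $K$.
Then $\calH_n=\calP_n$ and $\dim_{\bbQ}\calH_n=d_n$ for all $n\geq0$, and the coordinate ring of $\Pi_{\bz}$ generates $\MT(R)$.
\end{maintheorem}

For $K=\bbQ$ and $\bz=(1)$, this is the case $N=2$ of Theorem~\ref{thm:DeligneHirose}.
We do not know whether the hypotheses can be met with $r\geq4$.

The inequality $\dim_{\bbQ}\calP_n\leq d_n$ follows from the work of Deligne and Goncharov, so the task is to find $d_n$ linearly independent elements in $\calH_n$.
Proving such independence by reduction modulo a small prime goes back to Deligne \cite{Deligne2010} and Brown \cite{Brown2012}.
Willwacher \cite{WillwacherFree} and Seki \cite{Seki} give arguments of Brown's type that use the group action in place of the coproduct.
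In particular, Seki matches an upper bound by evaluating formal periods at Ihara products of associators and reducing the resulting matrix modulo $2$.
We also separate periods by evaluating them at many points of a torsor.
Our points, however, come from the absolute Galois group of $K$ through the $2$-adic realization.
The values are then integral from the start, and their leading terms modulo $2$ depend only on quadratic Kummer characters.
For this reason the proof requires no evaluation of a period, and no information about the generators of the motivic Lie algebra in weights greater than $1$.

The Galois action on pro-$\ell$ paths that we use is classical; see \cite{Deligne1989,Ihara1991,Wojtkowiak2004}.
Characteristic $2$ is also central to the recent upper bounds for the Grothendieck--Teichm\"uller Lie algebra \cite{OpenAI,WillwacherDD,Hirose2026}, and initial forms in pro-$2$ groups appear in this context in \cite{Markarian}.
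We use none of these upper bounds.

To state the estimate on which everything rests, let $\overline{K}$ be the algebraic closure of $K$ in $\bbC$, and put $G_K\coloneqq\Gal(\overline{K}/K)$.
Let $\pi$ be the maximal pro-$2$ quotient of the fundamental group of $C_{\bz}\otimes\overline{K}$ at the point $1$.
Let $P_0$ be the $\pi$-torsor of pro-$2$ paths from the tangent vector $1$ at $0$ to the point $1$.
It carries an action of $G_K$ and contains the straight path $\dch$.
We write $\calI$ for the augmentation ideal of the completed group algebra of $\pi$, with coefficients in $\bbF_2$ or $\bbZ_2$ according to the context.

\begin{maintheorem}\label{thm:mainD}
Let $\bz$ be a triangular sequence of length $r$.
For every $n\geq0$, the paths $g(\dch)$ with $g\in G_K$ span a subspace of dimension at least $d_0+d_1+\cdots+d_n$ in $\bbF_2[[P_0]]/\calI^{n+1}\bbF_2[[P_0]]$.
\end{maintheorem}

\section{The Galois action modulo $2$}\label{sec:galois}
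Throughout this section and the next, $\bz$ is a triangular sequence.
We compute the leading term of $g-1$ on paths for an arbitrary $g\in G_K$, and then specialize to $r+1$ elements adapted to $\bz$.

\subsection{Leading terms}
Let $s$ be the coordinate on $\bbP^1$.
For $0\leq k\leq r$, let $P_k$ be the set of pro-$2$ paths from the tangent vector $\partial/\partial s$ at $-z_k$ to the point $1$.
We compose paths from right to left, so that $P_k$ is a left $\pi$-torsor.
The group $G_K$ acts compatibly on $\pi$ and $P_k$.

Choose $p_k\in P_k$, and let $\iota_k$ be the small positive loop around $-z_k$ based at the tangent vector.
Then $g(\iota_k)=\iota_k^{\chi(g)}$, where $\chi$ is the $2$-adic cyclotomic character.
For suitable choices of the $p_k$, the loops $x_k\coloneqq p_k\iota_kp_k^{-1}$ with $0\leq k\leq r$ freely generate the pro-$2$ group $\pi$.
Hence the graded algebra of $\bbF_2[[\pi]]$ for the $\calI$-adic filtration is the free algebra
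\[
A\coloneqq\bbF_2\langle X_0,X_1,\dots,X_r\rangle,
\]
where $X_k$ is the class of $x_k-1$.
The graded module $\gr\bbF_2[[P_k]]$ is free of rank one over $A$, generated by the class of any path.
We identify it with $A$ by means of this generator.

For $g\in G_K$, define $\kappa_g\colon K^{\times}\to\bbF_2$ by $g(\sqrt{a})=(-1)^{\kappa_g(a)}\sqrt{a}$, and put
\begin{equation}\label{eq:h}
h_{g,k}\coloneqq\sum_{i=0}^r\kappa_g(1+z_i)X_i+\sum_{\substack{0\leq i\leq r\\ i\neq k}}\kappa_g(z_i-z_k)X_i.
\end{equation}
Let $\partial_g$ be the derivation of $A$ given by
\begin{equation}\label{eq:partial}
\partial_gX_k\coloneqq[h_{g,k},X_k]+\kappa_g(-1)X_k^2\qquad(0\leq k\leq r),
\end{equation}
and define a linear operator $D_{g,k}$ of degree $1$ on $A$ by
\begin{equation}\label{eq:D}
D_{g,k}(a)\coloneqq\partial_ga+a\,h_{g,k}.
\end{equation}

\begin{lemma}\label{lem:leading}
The operator $g-1$ on $\bbF_2[[P_k]]$ raises the $\calI$-adic filtration by one, and the induced operator of degree $1$ on $\gr\bbF_2[[P_k]]=A$ is $D_{g,k}$.
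\end{lemma}

\begin{proof}
Write $g(p_k)=yp_k$ with $y\in\pi$.
We first show that $y-1$ has class $h_{g,k}$ in $\calI/\calI^2=H_1(\pi,\bbF_2)$.
The double cover $\eta^2=s+z_i$ of $C_{\bz}$ has nontrivial monodromy along $x_i$ and trivial monodromy along the other generators.
Hence $X_i$ occurs in the class of $y-1$ exactly when $y$ interchanges the two points of this cover above $1$.

The element $g$ interchanges these two points exactly when $\kappa_g(1+z_i)=1$.
The fiber at the tangential base point consists of the two square roots of $z_i-z_k+q$ in the field of Puiseux series in $q=s+z_k$ over $\overline{K}$, and $g$ acts on their coefficients.
It interchanges them exactly when $i\neq k$ and $\kappa_g(z_i-z_k)=1$.
The path $p_k$ induces a bijection between the two fibers, and $g(p_k)$ induces the bijection $g\circ p_k\circ g^{-1}$.
These bijections differ exactly when $g$ acts nontrivially on one fiber and trivially on the other.
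This gives the coefficient of $X_i$ in \eqref{eq:h}.

Next, $g(x_k)=yx_k^{\chi(g)}y^{-1}$.
The $2$-adic integer $\chi(g)$ is odd, and $\binom{\chi(g)}{2}$ is odd exactly when $\chi(g)\equiv3\pmod 4$, that is, when $\kappa_g(-1)=1$.
Hence $g(x_k)-x_k$ lies in $\calI^2$, and its class is \eqref{eq:partial}.
Finally, the identity
\[
g(ab)-ab=(ga-a)b+a(gb-b)+(ga-a)(gb-b)
\]
shows by induction on the degree that $g-1$ raises the filtration by one on $\bbF_2[[\pi]]$ and on $\bbF_2[[P_k]]$.
It also shows that the induced operators satisfy the Leibniz rule, which gives \eqref{eq:D}.
\end{proof}

Let $L_v$ denote left multiplication by $v\in A$.
Directly from \eqref{eq:D}, we have
\begin{equation}\label{eq:commutator}
[D_{g,k},L_v]=L_{\partial_gv}.
\end{equation}

\subsection{The operators attached to a triangular sequence}
Let $g_0\in G_K$ be complex conjugation, so that $\kappa_{g_0}(a)=1$ if and only if $a<0$.
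The numbers $1+z_1,\dots,1+z_r$ are positive, so by (T2) they and $-1$ are independent modulo squares.
By Kummer theory, we can choose $g_1,\dots,g_r\in G_K$ with
\[
\kappa_{g_j}(-1)=0,\qquad\kappa_{g_j}(1+z_i)=\delta_{ij}\qquad(1\leq i,j\leq r).
\]
We abbreviate the subscript $g_j$ to $j$, writing $\kappa_j$, $h_{j,k}$, $\partial_j$, and $D_{j,k}$.
For $j\geq1$, the character $\kappa_j$ vanishes on $\Gamma_{j-1}$, and \eqref{eq:h} becomes
\begin{equation}\label{eq:hj}
h_{0,k}=\sum_{z_i<z_k}X_i,\qquad h_{j,k}=X_j+\sum_{i\neq k}\kappa_j(z_i-z_k)X_i\quad(j\geq1).
\end{equation}

For $1\leq m\leq r$, let
\[
A_m\coloneqq A/(X_{m+1},\dots,X_r)=\bbF_2\langle X_0,\dots,X_m\rangle.
\]
By \eqref{eq:partial}, the two-sided ideal generated by any one letter is stable under every $\partial_j$.
Hence $\partial_j$ and $D_{j,k}$ act on $A_m$ for all $j$ and $k$, including $k>m$.

\begin{lemma}\label{lem:top}
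Let $2\leq m\leq r$ and $0\leq k\leq r$.
Then $D_{m,k}$ acts on $A_m$ as $L_{X_m}$.
\end{lemma}

\begin{proof}
We claim that $z_l-z_i\in\Gamma_{m-1}$ whenever $0\leq i<l\leq r$ and $i\leq m$.
By (T4), we have $z_l\in\Gamma_1\subset\Gamma_{m-1}$, which settles the case $i=0$.
For $i\geq1$, write $z_l-z_i=z_l(1-z_i/z_l)$ and apply (T3).

By the claim and \eqref{eq:hj}, the image of $h_{m,l}$ in $A_m$ is $X_m$ for every $0\leq l\leq r$.
Hence $\partial_m$ acts on $A_m$ as $a\mapsto[X_m,a]$, and $D_{m,k}(a)=[X_m,a]+aX_m=X_ma$.
\end{proof}

In $A_1$ we use the elements
\[
X\coloneqq X_1,\qquad Z\coloneqq X_0+X_1,\qquad Y\coloneqq X^2+[Z,X].
\]
Put $\varepsilon_0\coloneqq0$ and $\varepsilon_k\coloneqq\kappa_1(z_k)$ for $k\geq1$.

\begin{lemma}\label{lem:bottom}
The following statements hold in $A_1$.
\begin{enumerate}
\item We have $\partial_0X=Y$ and $\partial_0Z=Z^2$.
\item For every $k$, we have $D_{1,k}(a)=Xa+\varepsilon_kaZ$.
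\item If $k\geq2$, then $h_{0,k}\in\{Z,Z+X\}$. If moreover $\varepsilon_k=1$, then $h_{0,k}=Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $A_1$ we have $h_{0,0}=0$ and $h_{0,1}=X_0$.
Thus $\partial_0X_0=X_0^2$ and $\partial_0X_1=X_1^2+[X_0,X_1]$, and (1) follows.

Since $z_1$ is a square, $\varepsilon_1=0$.
For $k\geq2$, condition (T3) gives $\kappa_1(z_1-z_k)=\kappa_1(z_k)=\varepsilon_k$.
By \eqref{eq:hj}, we therefore have $h_{1,k}=X+\varepsilon_kZ$ in $A_1$ for every $k$.
Taking $k=0,1$ shows that $\partial_1a=[X,a]$, and (2) follows.

For $k\geq2$, the image of $h_{0,k}$ is $X_0+X_1=Z$ if $z_k>z_1$, and $X_0=Z+X$ otherwise.
If $\varepsilon_k=1$, then $z_k$ is not a square, so $z_k>z_1$ by (T4).
This proves (3).
\end{proof}

\section{A lower bound for the Galois orbit of a path}\label{sec:orbit}
For $1\leq m\leq r$ and $0\leq k\leq r$, let $V_{m,k}$ be the smallest subspace of $A_m$ that contains $1$ and is stable under $D_{0,k},D_{1,k},\dots,D_{m,k}$.
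It is graded, and we denote its Hilbert series by $H_{m,k}(t)$.
Theorem~\ref{thm:mainD} concerns $H_{r,0}$.
We bound this series by adding one letter at a time, and the paths to the other punctures enter the induction.
Inequalities between power series are meant coefficientwise.

\subsection{Adding one letter}
For a free associative algebra on a given set of letters, let $\ad$ be the algebra homomorphism to its ring of linear endomorphisms that sends each letter $T$ to $a\mapsto[T,a]$.
The following lemma is a form of Lazard elimination; see \cite[Chapter~0]{Reutenauer1993}.

\begin{lemma}\label{lem:elimination}
Let $F$ be a free associative algebra over $\bbF_2$, and let $F\langle T\rangle$ be obtained by adjoining one more letter $T$.
For every $n\geq0$, the linear map
\[
F^{\otimes(n+1)}\longrightarrow F\langle T\rangle,\qquad a_1\otimes\cdots\otimes a_n\otimes b\longmapsto(\ad(a_1)T)\cdots(\ad(a_n)T)\,b
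\]
is injective, and its image is homogeneous of degree $n$ in $T$.
\end{lemma}

\begin{proof}
If $a$ is a word, then $\ad(a)T$ is $aT$ plus a sum of words $a'Ta''$ with $\lvert a'\rvert<\lvert a\rvert$.
Let $a_1,\dots,a_n,b$ be words.
Their image is then $a_1T\cdots a_nTb$ plus a sum of words $c_1T\cdots c_nTc$ for which $(\lvert c_1\rvert,\dots,\lvert c_n\rvert)$ is lexicographically smaller than $(\lvert a_1\rvert,\dots,\lvert a_n\rvert)$.
Thus the map is unitriangular in each total degree.
\end{proof}

\begin{proposition}\label{prop:base}
We have
\[
H_{1,0}(t)\geq\frac{1}{1-t-t^2},\qquad H_{1,k}(t)\geq\frac{1+t}{1-t-t^2}\quad(2\leq k\leq r).
\]
\end{proposition}

\begin{proof}
Regard $A_1$ as the free algebra on $Z$ and $X$.
Let $B$ be the subalgebra generated by $X$ and $[Z,X]$.
Lemma~\ref{lem:elimination}, applied with $F=\bbF_2[Z]$ and $T=X$, shows that $B$ is free on these two generators and that the sum $\sum_{e\geq0}BZ^e$ is direct.
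The algebra $B$ is then also free on $X$ and $Y$, and its Hilbert series is $1/(1-t-t^2)$.

Suppose first that $\varepsilon_k=0$.
Then $D_{1,k}=L_X$ by Lemma~\ref{lem:bottom}, and $[D_{0,k},D_{1,k}]=L_Y$ by \eqref{eq:commutator}.
Hence $V_{1,k}$ is a left $B$-module, and it contains $B$.
This proves the assertion for $k=0$.
If $k\geq2$, then $V_{1,k}$ also contains $D_{0,k}(1)=h_{0,k}\in\{Z,Z+X\}$, so it contains $B\oplus BZ$.

Suppose next that $\varepsilon_k=1$.
By Lemma~\ref{lem:bottom}, we have
\[
D_{0,k}(a)=\partial_0a+aZ,\qquad D_{1,k}(a)=Xa+aZ,\qquad[D_{0,k},D_{1,k}](a)=Ya+aZ^2.
\]
In particular, $V_{1,k}$ contains $1$ and $Z$.
Let $b$ be a word in $X$ and $Y$, and let $e\in\{0,1\}$.
Applying the corresponding word in the last two operators to $Z^e$ gives an element of $V_{1,k}$ that lies in $bZ^e+\sum_{e'>e}BZ^{e'}$.
It is homogeneous of the same degree as $bZ^e$.
Looking first at the components in $B$ and then at those in $BZ$, we see that these elements are linearly independent.
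\end{proof}

\begin{proposition}\label{prop:step}
For $2\leq m\leq r$ and $0\leq k\leq r$, we have
\[
H_{m,k}(t)\geq\frac{H_{m-1,k}(t)}{1-tH_{m-1,m}(t)}.
\]
\end{proposition}

\begin{proof}
Let $J$ be the two-sided ideal of $A_m$ generated by $X_m$, so that $A_m/J=A_{m-1}$.
Let $E\subset J$ be the smallest subspace that contains $X_m$ and is stable under $\partial_0,\dots,\partial_{m-1}$.
By Lemma~\ref{lem:top} and \eqref{eq:commutator}, the space $V_{m,k}$ is stable under $L_v$ for every $v\in E$.

We determine the image of $E$ in $J/J^2$.
In characteristic $2$ we have $[X_l^2,a]=[X_l,[X_l,a]]$.
Together with the Jacobi identity and \eqref{eq:partial}, this gives $[\partial_jX_l,a]=\ad(\partial_jX_l)a$ for all $a\in A_m$.
Thus the identity
\[
[\partial_j,\ad(c)]=\ad(\partial_jc)
\]
holds when $c$ is a letter, and hence for all $c\in A_m$ by the Leibniz rule.
Moreover, $\partial_jX_m\equiv\ad(h_{j,m})X_m\pmod{J^2}$.
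It follows that
\begin{equation}\label{eq:intertwine}
\partial_j\bigl(\ad(c)X_m\bigr)\equiv\ad(\partial_jc+c\,h_{j,m})X_m=\ad\bigl(D_{j,m}(c)\bigr)X_m\pmod{J^2}.
\end{equation}
The class of $\ad(c)X_m$ modulo $J^2$ depends only on the class of $c$ in $A_{m-1}$.
By \eqref{eq:intertwine}, the image of $E$ in $J/J^2$ is therefore $\ad(V_{m-1,m})X_m$.

Choose homogeneous bases $(a_{\mu})$ of $V_{m-1,m}$ and $(b_{\nu})$ of $V_{m-1,k}$.
By the preceding paragraph, there are homogeneous elements $v_{\mu}\in E$ with $v_{\mu}\equiv\ad(a_{\mu})X_m\pmod{J^2}$.
The image of $V_{m,k}$ in $A_{m-1}$ contains $V_{m-1,k}$, so there are also homogeneous elements $\widetilde{b}_{\nu}\in V_{m,k}$ with $\widetilde{b}_{\nu}\equiv b_{\nu}\pmod J$.
All the products $v_{\mu_1}\cdots v_{\mu_n}\widetilde{b}_{\nu}$ with $n\geq0$ lie in $V_{m,k}$, and
\[
v_{\mu_1}\cdots v_{\mu_n}\widetilde{b}_{\nu}\equiv(\ad(a_{\mu_1})X_m)\cdots(\ad(a_{\mu_n})X_m)\,b_{\nu}\pmod{J^{n+1}}.
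\]
For fixed $n$, their classes in $J^n/J^{n+1}$ are linearly independent by Lemma~\ref{lem:elimination}.
Hence the whole family is linearly independent.
Since $\deg v_{\mu}=\deg a_{\mu}+1$, counting its members by degree gives the inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mainD}}
\begin{proof}[Proof of Theorem~\ref{thm:mainD}]
Put $Q_m(t)\coloneqq1-mt-mt^2$.
We show by induction on $m$ that
\begin{equation}\label{eq:induction}
H_{m,0}(t)\geq\frac{1}{Q_m(t)},\qquad H_{m,k}(t)\geq\frac{1+t}{Q_m(t)}\quad(m<k\leq r).
\end{equation}
The case $m=1$ is Proposition~\ref{prop:base}.
Let $m\geq2$.
The coefficients of the right-hand side in Proposition~\ref{prop:step} are nondecreasing functions of the coefficients of $H_{m-1,k}$ and $H_{m-1,m}$.
We may therefore substitute the bounds for $m-1$, and \eqref{eq:induction} follows from
\[
Q_{m-1}(t)\left(1-\frac{t(1+t)}{Q_{m-1}(t)}\right)=Q_m(t).
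\]
In particular, the part of degree $i$ of $V_{r,0}$ has dimension at least $d_i$.

Let $N\subset\bbF_2[[P_0]]$ be the span of the paths $g(\dch)$, with the induced filtration.
It is stable under each $g_j-1$.
By Lemma~\ref{lem:leading}, the subspace $\gr N$ of $A$ is stable under $D_{0,0},\dots,D_{r,0}$.
It contains $1$, and hence it contains $V_{r,0}$.
The image of $N$ modulo $\calI^{n+1}\bbF_2[[P_0]]$ has dimension $\sum_{i\leq n}\dim\gr_iN$, which is thus at least $d_0+\cdots+d_n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:mainC}}\label{sec:periods}
We recall the facts on mixed Tate motives that we need and derive the upper bound for $\calP_n$.
We then convert Theorem~\ref{thm:mainD} into a lower bound for $\calH_n$.
In this section, $K$ and $\bz$ satisfy the hypotheses of Theorem~\ref{thm:mainC}.

\subsection{Motivic periods}
The category $\MT(R)$ has a canonical fiber functor $\omega=\bigoplus_n\omega_n$ over $\bbQ$, where we let $\omega_n(M)$ correspond to $\gr^W_{2n}M$.
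Let $\tau(\lambda)$ act on $\omega_n$ by $\lambda^n$.
Let $\omega_{\rB}$ be the Betti realization for the embedding $K\subset\bbR$, and let $F_{\infty}$ be its real Frobenius.
The latter is a tensor automorphism of order $2$ that acts on $\gr^W_{2n}$ by $(-1)^n$.

\begin{theorem}[Deligne--Goncharov {\cite[Sections~1, 2, and~4]{DeligneGoncharov2005}}]\label{thm:DG}
\leavevmode
\begin{enumerate}
\item We have $\Aut^{\otimes}(\omega)=U\rtimes\tau(\bbG_m)$, where $U$ is prounipotent. Its graded Lie algebra is free, and the generators of degree $n$ are dual to $\Ext^1(\bbQ(0),\bbQ(n))$. This group is $R^{\times}\otimes\bbQ$ for $n=1$ and $K_{2n-1}(K)\otimes\bbQ$ for $n\geq2$.
\item The $2$-adic realization is identified with $\omega_{\rB}\otimes\bbQ_2$, and $G_K$ acts on it by tensor automorphisms.
\item Under \textup{(T1)}, the coordinate ring $\calO(\Pi_{\bz})$ is the union of objects $M_n=W_{2n}\calO(\Pi_{\bz})$ of $\MT(R)$ with nonnegative weights. For $i\leq n$, the words of length $i$ in $\{0,\dots,r\}$ form a basis of $\omega_i(M_n)$.
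\item The space $\omega_{\rB}(M_n)$ is dual to the $\bbQ$-span of the topological paths modulo the $(n+1)$st power of the augmentation ideal, and $F_{\infty}$ is induced by complex conjugation of paths. The $2$-adic realization of $M_n$ is dual, as a $G_K$-module, to $(\bbZ_2[[P_0]]/\calI^{n+1}\bbZ_2[[P_0]])\otimes\bbQ_2$.
\end{enumerate}
\end{theorem}

For the realizations with tangential base points, see also \cite[Sections~13 and~15]{Deligne1989}.

Let $M\in\MT(R)$, $v\in\omega(M)$, and $\sigma\in\omega_{\rB}(M)^{\vee}$.
The \emph{motivic period} $[M,v,\sigma]$ is the function $\varphi\mapsto\sigma(\varphi(v))$ on the $\bbQ$-scheme $\Isom^{\otimes}(\omega,\omega_{\rB})$.
Its period is its value at the comparison isomorphism.
We let $\calP_n$ be the $\bbQ$-span of those $[M,v,\sigma]$ for which $M$ has nonnegative weights, $v\in\omega_n(M)$, and $\sigma\circ F_{\infty}=\sigma$; compare \cite[Section~2]{Brown2014}.
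For a word $w$ of length $n$, we put
\[
\Imot(w)\coloneqq[M_n,w,\dch].
\]
This function is unchanged if $M_n$ is replaced by a larger $M_{n'}$.
Since $\dch$ is fixed by complex conjugation, $\calH_n\subset\calP_n$.

The next lemma is the standard dimension count of \cite[Section~5]{DeligneGoncharov2005}, carried out for our ring.

\begin{lemma}\label{lem:upper}
There is a rational point $\varphi_0$ of $\Isom^{\otimes}(\omega,\omega_{\rB})$ such that, in the coordinates $(\lambda,u)\mapsto\varphi_0\tau(\lambda)u$ with $\lambda\in\bbG_m$ and $u\in U$, we have
\begin{equation}\label{eq:upper}
\calP_n\subset\bigoplus_{0\leq2j\leq n}\lambda^{2j}\calO(U)_{n-2j}.
\end{equation}
The right-hand side has dimension $d_n$.
\end{lemma}

\begin{proof}
A torsor under $U\rtimes\bbG_m$ over $\bbQ$ has a rational point $\varphi$.
Write $\varphi^{-1}F_{\infty}\varphi=u_0\tau(-1)$ with $u_0\in U(\bbQ)$.
Since $F_{\infty}^2=1$, conjugation by $\tau(-1)$ inverts $u_0$, and hence also its unique square root $u_0^{1/2}$ in $U(\bbQ)$.
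Thus $\varphi_0\coloneqq\varphi u_0^{1/2}$ satisfies $F_{\infty}\varphi_0=\varphi_0\tau(-1)$.

Let $[M,v,\sigma]$ be one of the generators of $\calP_n$, and let $\sigma_i$ be the restriction of $\sigma\circ\varphi_0$ to $\omega_i(M)$, extended by zero on the other degrees.
Then $\sigma_i=0$ if $i$ is odd or negative, and
\[
[M,v,\sigma](\varphi_0\tau(\lambda)u)=\sum_i\lambda^i\sigma_i(uv).
\]
The function $u\mapsto\sigma_i(uv)$ belongs to $\calO(U)_{n-i}$.
This proves \eqref{eq:upper}.

The field $K$ has one real place, $r-1$ complex places, and one prime above $2$.
Hence $R^{\times}$ has rank $r$.
By Borel \cite{Borel1974}, the group $K_{2n-1}(K)$ has rank $r$ for odd $n\geq3$ and rank $r-1$ for even $n$.
By Theorem~\ref{thm:DG}(1), the generating series of the dimensions of the right-hand side of \eqref{eq:upper} is
\[
\frac{1}{1-t^2}\left(1-\frac{rt+(r-1)t^2}{1-t^2}\right)^{-1}=\frac{1}{1-rt-rt^2}.\qedhere
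\]
\end{proof}

The class of $\Imot(w)$ in $\calO(U)$ that appears in Corollary~\ref{cor:Ktheory} is its coefficient of $\lambda^0$.

\subsection{Evaluation at Galois elements}
\begin{proposition}\label{prop:lower}
For every $n\geq0$, we have $\sum_{i=0}^n\dim_{\bbQ}\calH_i\geq\sum_{i=0}^nd_i$.
\end{proposition}

\begin{proof}
Put $\Lambda_n\coloneqq\bbZ_2[[P_0]]/\calI^{n+1}\bbZ_2[[P_0]]$.
Since $\pi$ is a free pro-$2$ group of finite rank, $\Lambda_n$ is a free $\bbZ_2$-module of finite rank.
Let $N_n\subset\Lambda_n$ be the submodule generated by the paths $g(\dch)$.
Elements of $\Lambda_n$ whose reductions modulo $2$ are linearly independent are linearly independent over $\bbZ_2$.
Theorem~\ref{thm:mainD} therefore gives $\rank N_n\geq d_0+\cdots+d_n$.

By Theorem~\ref{thm:DG}(2), each $g\in G_K$ determines a $\bbQ_2$-point $g^{-1}\varphi_0$ of $\Isom^{\otimes}(\omega,\omega_{\rB})$.
By Theorem~\ref{thm:DG}(4), for every word $w$ of length at most $n$ we have
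\begin{equation}\label{eq:evaluation}
\Imot(w)(g^{-1}\varphi_0)=\langle g^{-1}\varphi_0(w),\dch\rangle=\langle\varphi_0(w),g(\dch)\rangle.
\end{equation}
As $w$ runs over these words, the $\varphi_0(w)$ form a basis of the dual of $\Lambda_n\otimes\bbQ_2$.
The matrix \eqref{eq:evaluation}, with rows indexed by $w$ and columns by $g$, thus has rank equal to $\rank N_n$.
Every $\bbQ$-linear relation among the functions $\Imot(w)$ is also a relation among its rows.
Hence $\rank N_n\leq\sum_{i\leq n}\dim_{\bbQ}\calH_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainC}]
By Lemma~\ref{lem:upper}, we have $\dim_{\bbQ}\calH_i\leq\dim_{\bbQ}\calP_i\leq d_i$ for all $i$.
Proposition~\ref{prop:lower} forces all these inequalities to be equalities.
Thus
\begin{equation}\label{eq:equality}
\calH_n=\calP_n=\bigoplus_{0\leq2j\leq n}\lambda^{2j}\calO(U)_{n-2j}.
\end{equation}

Taking coefficients of $\lambda^0$ in \eqref{eq:equality}, we see that $\calO(U)$ is spanned by matrix coefficients of the representations $\omega(M_n)$.
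Hence $U$ acts faithfully on $\omega(\calO(\Pi_{\bz}))$.
An element $\tau(\lambda)u$ acts by $\lambda$ on the nonzero space $\omega(\gr^W_2M_1)$, so the whole group $U\rtimes\bbG_m$ acts faithfully.
By Tannakian duality, the objects $M_n$ generate $\MT(R)$.
\end{proof}

\section{Proof of main results}
It remains to check the hypotheses of Theorem~\ref{thm:mainC} for the three rows of \eqref{eq:table}.
To show that an element is not a square, we use the following observation.
If $a$ is a simple root of $f$ modulo an odd prime $p$, then Hensel's lemma gives an embedding $K\hookrightarrow\bbQ_p$ with $\alpha\equiv a\pmod p$.
An element whose image is a quadratic nonresidue modulo $p$ is then not a square in $K$.
We write $\operatorname{ord}$ for the normalized valuation at the prime above $2$.

\subsection{The cubic fields}
The polynomials in (a) and (b) have discriminants $-23$ and $-44$.
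Each is irreducible, has exactly one real root $\alpha>1$, and has Galois group $S_3$.
In both cases $\alpha$ is a unit.

\begin{lemma}\label{lem:cubic}
In cases \textup{(a)} and \textup{(b)}, the field $K$ has exactly one prime above $2$, and $\bz$ is triangular.
\end{lemma}

\begin{proof}
In case (a), the polynomial $f$ is irreducible modulo $2$, so $2$ is inert.
From $\alpha^3=\alpha+1$ we get $\alpha^4=\alpha^2+\alpha$, $\alpha^5=\alpha^2+\alpha+1$, and $\alpha^7=2\alpha^2+2\alpha+1$.
Therefore
\[
1+z_1=\alpha^5,\qquad1+z_2=2\alpha^5,\qquad1-z_1/z_2=\alpha^{-2},\qquad z_2(1+z_1)=\alpha^{12}.
\]
Since $z_1$ is a square and $z_2>z_1$, this gives (T1), (T3), and (T4).
The polynomial $f$ has the simple root $2$ modulo $5$, so $\alpha$ is not a square.
As $\operatorname{ord}(1+z_1)=0$ and $\operatorname{ord}(1+z_2)=1$, condition (T2) follows.

In case (b), the polynomial $f(1+x)=x^3+2x^2-2$ is Eisenstein at $2$.
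Hence $2$ is totally ramified, $\alpha-1\in R^{\times}$, and $\operatorname{ord}(\alpha-1)=1$.
The equation $f(\alpha)=0$ can be written either as $\alpha+1=\alpha^2(\alpha-1)$ or as $(\alpha^2+1)(\alpha-1)=2\alpha$.
Therefore
\[
1+z_1=\frac{2\alpha}{\alpha-1},\qquad1+z_2=2,\qquad1-z_1/z_2=-\alpha^2(\alpha-1)^2.
\]
Since $z_1$ and $z_2$ are squares, this gives (T1), (T3), and (T4).
The polynomial $f$ has the simple root $3$ modulo $7$, and there $1+z_1\equiv3$ is a nonresidue.
As $\operatorname{ord}(1+z_1)=2$ and $\operatorname{ord}(1+z_2)=3$, condition (T2) follows.
\end{proof}

\subsection{The quintic field}
We now take
\begin{equation}\label{eq:quintic}
f(x)=x^5-x^4+2x^2-x+1=(x-1)^2(x+1)(x^2+1)+2x^2.
\end{equation}

\begin{lemma}\label{lem:quinticfield}
The polynomial \eqref{eq:quintic} is irreducible with Galois group $S_5$.
It has exactly one real root $\alpha$, and $\alpha<-1$.
The prime $2$ is totally ramified in $K=\bbQ(\alpha)$, and $\operatorname{ord}(\alpha-1)=1$.
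\end{lemma}

\begin{proof}
The polynomial
\[
f(1+x)=x^5+4x^4+6x^3+6x^2+4x+2
\]
is Eisenstein at $2$.
This gives the irreducibility and the last assertion.
By \eqref{eq:quintic}, we have $f(x)>0$ for $x\geq-1$.
For $x<-1$, the derivative $f'(x)=(5x^4-1)-4x(x^2-1)$ is positive.
Hence there is exactly one real root, and it is less than $-1$.

The values of $f$ at $0,1,-1,2,-2$ are $1,2,2,23,-37$, so $f$ has no root modulo $5$.
Both factors in
\[
f(x)\equiv(x^2-2x-1)(x^3+x^2+3x-1)\pmod5
\]
are therefore irreducible, and the cube of a Frobenius element at $5$ is a transposition.
A transitive subgroup of $S_5$ containing a transposition is $S_5$.
\end{proof}

\begin{lemma}\label{lem:quintic}
In case \textup{(c)}, the sequence $\bz=\bigl(\alpha^2,\frac{\alpha-1}{\alpha+1},1\bigr)$ is triangular.
\end{lemma}

\begin{proof}
The entries are positive because $\alpha<-1$.
The element $\alpha$ is a unit, and \eqref{eq:quintic} gives
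\begin{equation}\label{eq:unit}
(\alpha-1)^2(\alpha+1)(\alpha^2+1)=-2\alpha^2.
\end{equation}
Hence $\alpha-1$, $\alpha+1$, $\alpha^2+1$, and
\[
\beta\coloneqq\frac{\alpha^2+1}{\alpha^2(\alpha-1)}
\]
belong to $R^{\times}$.
We use the two polynomial identities
\begin{align*}
x^4(x-1)^3(x+1)-(x^2+1)^2&=(x^3-x^2-x-1)f(x),\\
x^2(x-1)(x^3+x^2-x+1)+(x^2+1)^2&=(x+1)f(x).
\end{align*}
The first gives $\alpha^2-1=\beta^2$.
Thus $z_2=\beta^2/(\alpha+1)^2$, so all three entries of $\bz$ are squares and (T4) holds.
The two identities and \eqref{eq:unit} also give
\begin{align*}
1-z_1/z_2&=-\frac{\alpha^3+\alpha^2-\alpha+1}{\alpha-1}=(\alpha\beta)^2,\\
1-z_1/z_3&=1-\alpha^2=-\beta^2,\\
1-z_2/z_3&=\frac{2}{\alpha+1}=-(1+z_1)\left(\frac{\alpha-1}{\alpha}\right)^2,
\end{align*}
which proves (T3).
Furthermore,
\[
1+z_1=\alpha^2+1,\qquad1+z_2=\frac{2\alpha}{\alpha+1}=-\alpha(\alpha^2+1)\left(\frac{\alpha-1}{\alpha}\right)^2,\qquad1+z_3=2.
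\]
All six of these elements lie in $R^{\times}$, so (T1) holds.

For (T2), we must show that $\alpha^2+1$, $-\alpha$, and $2$ are independent modulo squares.
We have $\operatorname{ord}(2)=5$ and $\operatorname{ord}(\alpha\pm1)=1$, so $\operatorname{ord}(\alpha^2+1)=2$ by \eqref{eq:unit}.
Since also $\operatorname{ord}(-\alpha)=0$, no relation can involve $2$.
Modulo $11$, the polynomial $f$ has the simple root $-4$, because $f(-4)=-11\cdot113$ and $f'(-4)\equiv1$.
There $-\alpha\equiv4$ is a residue and $\alpha^2+1\equiv6$ is a nonresidue.
Hence neither $\alpha^2+1$ nor $-\alpha(\alpha^2+1)$ is a square.
Modulo $23$, the polynomial $f$ has the simple root $2$, because $f(2)=23$ and $f'(2)=55$.
There $-\alpha\equiv-2$ is a nonresidue, so $-\alpha$ is not a square.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:mainA} and~\ref{thm:mainB} and Corollary~\ref{cor:Ktheory}]
In each row of \eqref{eq:table}, the field $K$ has degree $2r-1$ and exactly one real place.
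By Lemmas~\ref{lem:cubic}, \ref{lem:quinticfield}, and~\ref{lem:quintic}, it has exactly one prime above $2$, and $\bz$ is triangular.
Good reduction is condition (T1), and the other assertions of the two theorems follow from Theorem~\ref{thm:mainC}.
Taking coefficients of $\lambda^0$ in \eqref{eq:equality} shows that the classes of the $\Imot(w)$ of length $n$ span $\calO(U)_n$.
For $n\geq2$ this space contains $K_{2n-1}(K)\otimes\bbQ$, which proves the corollary.
\end{proof}

\end{document}
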